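\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\par\medskip}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}

\begin{document}
\begin{center}
{\LARGE Sharp phase transition and critical scaling for the arboreal gas with hierarchical interactions}\\[3mm]
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
We study weighted random spanning forests, or equivalently the $H^{0|2}$ sigma model, on a hierarchical lattice. For arbitrary couplings, we show that there is at most one critical point and that tree sizes have exponential tails below it. In every spectral dimension $d>2$, a unique giant tree exists precisely above the critical point. At that point, the renormalization group trajectory converges, and its limit is non-Gaussian if and only if $d<6$. The proofs use no small parameter.
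\footnote{MSC2020 subject classifications: Primary 60K35; Secondary 82B27, 82B28.}
\end{abstract}

\section{Introduction and results}

The arboreal gas is Bernoulli bond percolation conditioned to have no cycles. Caracciolo, Jacobsen, Saleur, Sokal, and Sportiello showed in \cite{CJSSS} that it has a hidden continuous supersymmetry. It can be written as a non-linear sigma model with values in the hyperbolic superspace $H^{0|2}$ or $H^{2|4}$. On $\mathbb Z^2$ the model never percolates \cite{BCHS}, whereas on $\mathbb Z^d$, $d\ge3$, it percolates for large edge weights \cite{BCH}. The infinite trees are studied in \cite{HH}.

Much less is known about the transition itself. One expects a single critical point, exponential decay everywhere below it, and upper critical dimension six; see \cite{DGS} and the open problems in \cite{BCHS}. The transition has been analyzed by explicit computation on the complete graph \cite{LP,MY} and on wired regular trees \cite{Easo,RX}. Elsewhere, the usual methods of percolation theory do not apply, because the FKG inequality fails. Monotonicity of connection probabilities would follow from the negative correlation conjecture of Kahn \cite{Kahn} and Grimmett and Winkler \cite{GW}. This conjecture is known up to a constant factor \cite{BH,LL}, and Purbhoo \cite{Pur} recently proved it for adjacent edges.

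In the present paper, we settle uniqueness, sharpness, and the value of the upper critical dimension on the hierarchical lattice. We also construct the critical limit, including the range $2<d<6$ where it is not of mean-field type. The corresponding questions on $\mathbb Z^d$ are not resolved here.

\subsection{The arboreal gas}

Let $G$ be a finite graph, possibly with parallel edges, with weights $W_e>0$. A forest is an acyclic set $F$ of edges. Its trees are the connected components, including isolated vertices, and $|T|$ is the number of vertices of a tree $T$. The arboreal gas is the probability measure on forests with
\[
\P(F)\propto\prod_{e\in F}W_e .
\]
An external field $h>0$ is introduced by joining every vertex to an extra vertex $\mathfrak g$ by an edge of weight $h$. This multiplies the partition function by
\begin{equation}\label{eq:Z}
Z(h):=\E\Big[\prod_T(1+h|T|)\Big].
\end{equation}
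If $G$ is transitive with $N$ vertices, then the probability that a given vertex is connected to $\mathfrak g$ equals
\begin{equation}\label{eq:M}
M(h):=1-\frac{Z'(h)}{NZ(h)} .
\end{equation}
In the $H^{0|2}$ model, $M(h)$ is the magnetization and $e^{-Nh}Z(h)$ is the Laplace transform of the $z$-component of the total spin \cite{BCHS}. Our proofs use only the forest description.

\paragraph{Aim of this paper.}
We determine the behavior of $Z$, $M$, and the largest trees in large hierarchical graphs. A Ward identity reduces the model to a deterministic system of repelling particles on a half-line. All results are derived from three comparison principles for this system.

\subsection{Hierarchical model}

Fix an integer $L\ge2$, couplings $J_1,J_2,\ldots>0$, and $\beta>0$. Let $\Lambda_n=\{1,\ldots,L\}^n$. A $k$-block is a maximal set of points whose last $n-k$ coordinates agree; it has $L^k$ elements. For each $1\le k\le n$, we join any two points in a common $k$-block by an edge of \emph{level} $k$ and weight $\beta J_k$. Merging parallel edges does not change the law of the partition into trees. It gives the complete graph with weights $\beta\sum_{k=d_H(i,j)}^nJ_k$, where $d_H$ is the hierarchical distance.

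We write $\P_{n,\beta}$ and $\E_{n,\beta}$ for this model, and $Z_n(\beta,h)$ and $M_n(\beta,h)$ for \eqref{eq:Z} and \eqref{eq:M}. Let $T_o$ be the tree of a fixed vertex. The susceptibility and the typical size of a large tree are
\[
\chi_n(\beta):=\E_{n,\beta}|T_o|,\qquad s_n(\beta):=\frac{\E_{n,\beta}|T_o|^2}{\E_{n,\beta}|T_o|}.
\]

\begin{theorem}[Uniqueness and sharpness of the transition]\label{thm:sharp}
For arbitrary couplings, $M_n(\beta,h)$ and $\chi_n(\beta)$ are non-decreasing in $n$ and in $\beta$. Set
\[
M(\beta,h):=\lim_{n\to\infty}M_n(\beta,h),\qquad \theta(\beta):=\lim_{h\downarrow0}M(\beta,h),
\]
and $\beta_c:=\inf\{\beta:\theta(\beta)>0\}\in[0,\infty]$.
\begin{enumerate}
\item For $\beta<\beta_c$, one has $\chi:=\sup_n\chi_n(\beta)<\infty$, and for all $n$ and $m$,
\begin{equation}\label{eq:tail}
\P_{n,\beta}(|T_o|\ge m)\le2e^{-m/(4\chi^2)} .
\end{equation}
\item For $\beta>\beta_c$, one has $\theta(\beta)\ge1-\sqrt{\beta_c/\beta}$.
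\end{enumerate}
\end{theorem}

For the remaining results, we take a real number $d>2$ and
\begin{equation}\label{eq:J}
J_k=\rho^{-2k},\qquad \rho:=L^{1/2+1/d}\in(\sqrt L,L).
\end{equation}
The corresponding Laplacian has spectral dimension $d$. For $L=\ell^d$ with integers $\ell$ and $d$, it is the usual hierarchical substitute for the Laplacian on $\mathbb Z^d$.

\begin{theorem}[The giant tree]\label{thm:giant}
Assume \eqref{eq:J}. Then $0<\beta_c<\infty$ and $\theta(\beta_c)=0$. For every $\beta>0$, the sizes of the largest and the second largest tree, divided by $L^n$, converge in probability to $\theta(\beta)$ and $0$, respectively.
\end{theorem}

\begin{theorem}[The critical limit]\label{thm:crit}
Assume \eqref{eq:J} and $\beta=\beta_c$. There are $A,A'\in(0,\infty)$, depending on $L$ and $d$, such that as $n\to\infty$,
\begin{equation}\label{eq:asymp}
\chi_n\sim AL^{2n/d},\qquad
s_n\sim A'\cdot
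\begin{cases}
L^{(1/2+1/d)n}&\text{if }2<d<6,\\
n^{-1/2}L^{2n/3}&\text{if }d=6,\\
L^{4n/d}&\text{if }d>6.
\end{cases}
\end{equation}
Moreover, locally uniformly in $z\in\mathbb C$,
\begin{equation}\label{eq:limit}
e^{-zL^n/\rho^n}Z_n(\beta_c,z/\rho^n)\longrightarrow
\begin{cases}
\prod_{i\ge1}(1+\zeta_iz)e^{-\zeta_iz}&\text{if }2<d<6,\\
e^{-Az^2/2}&\text{if }d\ge6,
\end{cases}
\end{equation}
with numbers $\zeta_1\ge\zeta_2\ge\dots\ge0$ satisfying $\sum_i\zeta_i^2=A$.
\end{theorem}

For $d<6$, the limit vanishes at $z=-1/\zeta_1$, so it is not Gaussian.

\begin{corollary}\label{cor:delta}
Assume \eqref{eq:J}. As $h\downarrow0$,
\[
M(\beta_c,h)\asymp
\begin{cases}
h^{(d-2)/(d+2)}&\text{if }2<d<6,\\
h^{1/2}|\log h|^{1/4}&\text{if }d=6,\\
h^{1/2}&\text{if }d>6.
\end{cases}
\]
\end{corollary}

\subsection{Effective one-dimensional particle system}

A \emph{configuration} is a finite list $x=(x_1\ge\dots\ge x_m>0)$, extended by zeros when convenient. We set
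\[
S_k(x):=\sum_{i\le k}x_i,\qquad p_k(x):=\sum_ix_i^k,\qquad P_x(h):=\prod_i(1+hx_i),
\]
and call $p_1(x)$ the total mass. We write $x\preceq y$ if $S_k(x)\le S_k(y)$ for all $k$. This is weak majorization. For $h\ge0$, the configuration $\Sigma_hx$ has entries $x_i/(1+hx_i)$.

The \emph{gaps} of $x$ are the spacings $g_i(x):=1/x_{i+1}-1/x_i$, $1\le i<m$, between the zeros of $P_x$. We call $x$ \emph{denser} than $y$ if $x$ is at least as long as $y$ and $g_i(x)\le g_i(y)$ whenever $g_i(y)$ is defined.

For $t\ge0$, put
\begin{equation}\label{eq:Q}
Q_{x,t}(h):=\sum_F\ \prod_{\{i,j\}\in F}(tx_ix_j)\ \prod_T\Big(1+h\sum_{i\in T}x_i\Big),
\end{equation}
where $F$ runs over the forests of the complete graph on $\{1,\ldots,m\}$ and $T$ over the trees of $F$. Our results on the hierarchical model rest on the following statement.

\begin{theorem}[Comparison principles]\label{thm:flow}
For every configuration $x$ and $t\ge0$, there is a unique configuration $\Phi_tx$ with $Q_{x,t}=Q_{x,t}(0)P_{\Phi_tx}$. It has the same length and total mass as $x$. Furthermore:
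\begin{enumerate}
\item[(a)] If $x\preceq y$ and $s\le t$, then $\Phi_sx\preceq\Phi_ty$.
\item[(b)] Let $h>0$ and $b:=p_1(\Sigma_h\Phi_tx)$. There is $h'\in[h,h+tp_1(x)]$ with
\[
p_1(\Sigma_{h'}x)=b\qquad\text{and}\qquad\Phi_t\Sigma_{h'}x\preceq\Sigma_h\Phi_tx .
\]
\item[(c)] Let $x$ be denser than $y$. Then $\Phi_ty\preceq\Phi_tx$, or else $\Phi_tx$ is denser than $\Phi_ty$ and $(\Phi_tx)_1<(\Phi_ty)_1$.
\end{enumerate}
\end{theorem}

Part (a) gives monotonicity in $\beta$. Part (b) exchanges an external field for a decrease of $\beta$, and gives sharpness. Part (c) compares the critical trajectory with its own shift by one level, and gives convergence.

\subsection{Discussion}

The closest earlier work is Hutchcroft's analysis \cite{Hut} of critical Bernoulli percolation on the hierarchical lattice. The three regimes in \eqref{eq:asymp} also appear there. Our treatment of $d\ge6$, through differential equations for power sums, follows his approach. Below the upper critical dimension, \cite{Hut} gives estimates up to constants. For forests, we obtain convergence in this regime as well. On the other hand, monotonicity and sharpness are classical for percolation, and here they have to be proved.

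Non-Gaussian limits for Dyson's hierarchical spin model were constructed perturbatively in \cite{BS}, and a three-dimensional fixed point was constructed with computer assistance in \cite{KW}. The Lee--Yang property was used for the four-dimensional model in \cite{HHW}. For the hierarchical $H^{2|2}$ model, Disertori, Merkl, and Rolles \cite{DMR} found an exact reduction to a smaller $H^{2|2}$ model. Our reduction instead keeps track of all zeros of $Z_n$.

That these zeros are real also follows from \cite[Lemma 5.1]{Pur}; we include a direct proof. Their motion is a variant of the motion of zeros under the backward heat flow, cf.\ \cite{CSV}. For linear operators preserving real-rootedness, preservation of majorization is studied in \cite{BB}. Our inequality \eqref{eq:key} plays the role of the Aizenman--Barsky inequality \cite{AB}, and its form resembles Vanneuville's comparison for percolation \cite{Van}. To our knowledge, parts (a)--(c) of Theorem~\ref{thm:flow} are new.

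The limit \eqref{eq:limit} concerns the generating function $Z_n$. We do not claim that the critical tree sizes converge in law, nor that the limit is unchanged when finitely many couplings are modified.

\paragraph{How this paper is organized.}
Section~\ref{sec:particles} treats the particle system and proves Theorem~\ref{thm:flow}. Section~\ref{sec:hier} applies it to the hierarchical model. Positive constants $c$ and $C$ depend only on $L$ and $d$, and may change from line to line.

\section{Comparison principles for the particle system}\label{sec:particles}

\subsection{Notation}

We write $\lambda_i:=1/x_i$. For a configuration with distinct entries, let
\[
v_i(x):=\sum_{j\ne i}\frac{x_i^2x_j^2}{x_i-x_j},\qquad
\F_k(x):=\sum_{i\le k}v_i(x)=\sum_{i\le k<j}\frac{x_i^2x_j^2}{x_i-x_j}.
\]
The flux $\F_k$ is homogeneous of degree three. It is positive if $k\ge1$ is less than the length of $x$, and zero for larger $k$.

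We use two standard facts about majorization \cite{MOA}. If $x\preceq y$, then $\sum_i\varphi(x_i)\le\sum_i\varphi(y_i)$ for every increasing convex $\varphi$ with $\varphi(0)=0$. If in addition the lengths and total masses agree, this holds for every convex $\varphi$.

\subsection{An illustrative example}

For two unit masses, $Q_{x,t}(h)=(1+h)^2+t(1+2h)$. With $p=t/(1+t)$, we get
\[
\Phi_t(1,1)=(1+\sqrt p,\ 1-\sqrt p).
\]
The actual list of tree sizes is random: it is $(2)$ with probability $p$ and $(1,1)$ otherwise. The deterministic list $\Phi_t(1,1)$ has the same generating function \eqref{eq:Z}, and it increases in the order $\preceq$ with $t$. The next lemma shows that the higher levels of the hierarchy see a block only through this generating function. We may therefore replace the random list by the deterministic one at every level.

\subsection{Ward identity and motion of the zeros}

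For $a>0$, let $V_a$ be the linear span of the polynomials $P_x$ with $p_1(x)=a$. For $P\in V_a$, set
\[
\A_aP:=-\tfrac12P''+aP'+\frac{P'-aP}{h}.
\]

\begin{lemma}[Ward identity]\label{le:ward}
The operator $\A_a$ maps $V_a$ to itself and lowers the degree. If $p_1(x)=a$, then $Q_{x,t}=e^{t\A_a}P_x$.
\end{lemma}

\begin{proof}
Put $y_i=x_i/(1+hx_i)$, so that $x_i-y_i=hx_iy_i$. Then
\[
\frac{\A_aP_x}{P_x}=-\sum_{i<j}y_iy_j+a\sum_iy_i-\sum_ix_iy_i
=\sum_{i<j}y_iy_j\big(1+h(x_i+x_j)\big).
\]
This says that
\begin{equation}\label{eq:merge}
\A_aP_x=\sum_{i<j}x_ix_jP_{x^{ij}},
\end{equation}
where $x^{ij}$ arises from $x$ by replacing $x_i$ and $x_j$ with their sum. The first claim follows.

Differentiating \eqref{eq:Q} in $t$ marks one edge of the forest. A forest with a marked edge is the same as a forest together with an additional edge joining two of its trees. Applying \eqref{eq:merge} to the list of tree masses gives $\partial_tQ_{x,t}=\A_aQ_{x,t}$. Since $Q_{x,t}$ is a polynomial in $t$ and $Q_{x,0}=P_x$, the second claim follows.
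\end{proof}

\begin{lemma}[Motion of the zeros]\label{le:motion}
The configuration $\Phi_tx$ exists, has the length and total mass of $x$, and is continuous in $(t,x)$ for fixed length. One has
\begin{equation}\label{eq:scale}
\Phi_{s+t}=\Phi_s\Phi_t,\qquad\Phi_t(rx)=r\Phi_{r^2t}x\quad(r>0).
\end{equation}
For $t>0$, the entries $x_i$ of $\Phi_tx$ are distinct and satisfy
\begin{equation}\label{eq:ode}
\dot x_i=v_i(x),\qquad\text{equivalently}\qquad
\dot\lambda_i=\sum_{j\ne i}\Big(\frac1{\lambda_j}+\frac1{\lambda_i-\lambda_j}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $m$ be the length of $x$ and $a=p_1(x)$. The polynomial $Q=Q_{x,t}$ has degree $m$ and positive coefficients, and its leading coefficient does not depend on $t$. Moreover, $Q'(0)=aQ(0)$.

Assume first that $x$ has distinct entries. As long as the zeros $-\lambda_i$ of $Q$ are real and simple, we have $a=\sum_j1/\lambda_j$ and
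\[
\dot\lambda_i=\frac{\A_aQ}{Q'}(-\lambda_i)=\sum_{j\ne i}\frac1{\lambda_i-\lambda_j}+a-\frac1{\lambda_i}.
\]
This is \eqref{eq:ode}. For the gaps, it gives
\begin{equation}\label{eq:gap}
\frac{\dot g_i}{g_i}=\frac2{g_i^2}-\sum_{j\ne i,i+1}\frac1{(\lambda_j-\lambda_i)(\lambda_j-\lambda_{i+1})}+\frac1{\lambda_i\lambda_{i+1}} .
\end{equation}
If $g_i$ is the smallest gap, the sum is at most
\[
\frac2{g_i^2}\sum_{l=1}^{m-1}\frac1{l(l+1)}=\frac2{g_i^2}\Big(1-\frac1m\Big).
\]
Hence $\min_ig_i(t)^2\ge4t/m$. The zeros therefore never collide, and they stay real and simple for all $t$.

This bound does not depend on the initial gaps. By continuity of zeros, for every $x$ the zeros of $Q_{x,t}$ are real, and they are simple when $t>0$. So \eqref{eq:ode} holds in general. The two identities in \eqref{eq:scale} follow from Lemma~\ref{le:ward} and from \eqref{eq:Q}, respectively.
\end{proof}

We record two consequences of \eqref{eq:ode}. First, symmetrizing in $i$ and $j$ gives
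\begin{equation}\label{eq:power}
\dot p_k=\frac k2\sum_{l=2}^k\big(p_lp_{k+2-l}-p_{k+2}\big),\qquad k\ge2 .
\end{equation}
In particular, $\dot p_2=p_2^2-p_4$ and $\dot p_3=3(p_2p_3-p_5)$.

Second, let $x(t)$ solve \eqref{eq:ode}, let $h(t)\ge0$ be differentiable, and put $y(t)=\Sigma_{h(t)}x(t)$. Then $1/y_i=\lambda_i+h$. The differences $\lambda_i-\lambda_j$ in \eqref{eq:ode} are not affected by this shift, so
\begin{equation}\label{eq:shift}
\dot y_i=v_i(y)-y_i^2\Big(\dot h+\sum_{j\ne i}(x_j-y_j)\Big).
\end{equation}

\subsection{Bounds on the flux}

\begin{lemma}[Monotonicity of the flux]\label{le:flux}
Let $z\preceq y$ be configurations with distinct entries. If $S_k(z)=S_k(y)$, then $\F_k(z)\le\F_k(y)$.
\end{lemma}

\begin{proof}
We may assume $z_{k+1}>0$. The hypotheses give
\[
(z_i)_{i\le k}\preceq(y_i)_{i\le k},\qquad(z_j)_{j>k}\preceq(y_j)_{j>k},
\]
with equal total masses in the first relation. They also give $z_{k+1}\le y_{k+1}<y_k\le z_k$. On the set $a>b\ge0$, the function
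\[
\frac{a^2b^2}{a-b}=b^2\Big(a+b+\frac{b^2}{a-b}\Big)
\]
is convex in $a$. It is increasing and convex in $b$, and vanishes at $b=0$. Thus $\F_k(z)$ does not decrease when we replace first the entries with index at most $k$, and then the remaining entries, by those of $y$.
\end{proof}

\begin{lemma}[Supersolutions]\label{le:super}
Let $y(t)$, $t\ge0$, be a continuous path of configurations with fixed length and total mass. For $t>0$, assume that it is $C^1$, has distinct entries, and satisfies $\frac d{dt}S_k(y)\ge\F_k(y)$ for all $k$. If $x\preceq y(0)$, then $\Phi_tx\preceq y(t)$ for all $t$.
\end{lemma}

\begin{proof}
Let $z(t)=\Phi_tx$, $r>1$, and $\tilde y(t)=ry(r^3t)$. Then $\frac d{dt}S_k(\tilde y)\ge r\F_k(\tilde y)$. At time zero, $S_k(\tilde y)>S_k(z)$ for all $k\ge1$, and only finitely many of these conditions are distinct.

Suppose there is a first time at which equality holds for some $k$. The total masses are constant and strictly ordered, so $k$ is less than the length of $\tilde y$. Hence $\F_k(\tilde y)>0$. By Lemma~\ref{le:flux},
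\[
\frac d{dt}\big(S_k(\tilde y)-S_k(z)\big)\ge r\F_k(\tilde y)-\F_k(z)>0
\]
at that time. This is impossible at a first zero. Letting $r\downarrow1$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flow}}

\begin{proof}
Existence of $\Phi_tx$ was shown in Lemma~\ref{le:motion}.

(a) By Lemma~\ref{le:super}, $\Phi_sx\preceq\Phi_sy$. Since $\F_k\ge0$, also $\Phi_sy\preceq\Phi_ty$.

(b) Let $x(s)=\Phi_sx$. Since $0<b<p_1(x)$, there is a unique $h(s)>0$ for which $y(s):=\Sigma_{h(s)}x(s)$ has total mass $b$. The function $h(s)$ is continuous, it is $C^1$ for $s>0$, and $h(t)=h$. Summing \eqref{eq:shift} over $i$ gives
\[
\dot h=-\frac1{p_2(y)}\sum_iy_i^2\sum_{j\ne i}(x_j-y_j)\in[-p_1(x),0].
\]
Thus $h':=h(0)$ lies in the stated interval. By \eqref{eq:shift} again,
\[
\dot y_i-v_i(y)=y_i^2\big(x_i-y_i-\gamma(s)\big)
\]
with $\gamma(s)$ independent of $i$. The numbers $x_i-y_i=h(s)x_i^2/(1+h(s)x_i)$ decrease in $i$. So the terms $\dot y_i-v_i(y)$ are non-negative up to some index and non-positive afterwards. Their total is zero, and therefore all their partial sums are non-negative. Lemma~\ref{le:super} yields $\Phi_ty(0)\preceq y(t)$.

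(c) Let $\tau:=\inf\{s\ge0:(\Phi_sx)_1\ge(\Phi_sy)_1\}$. We claim that $\Phi_sx$ is denser than $\Phi_sy$ for every finite $s\le\tau$. By continuity, it suffices to treat $s<\tau$. Add $i\varepsilon$ to both $1/x_i$ and $1/y_i$. This keeps $x$ denser than $y$, and for small $\varepsilon$ it preserves the strict inequality between the first entries on $[0,s]$. Letting $\varepsilon\downarrow0$ at the end, we may thus assume that all initial gaps are positive.

With $\omega(u):=1/(u(u+g_i))$, equation \eqref{eq:gap} reads
\begin{equation}\label{eq:gap2}
\dot g_i=\frac2{g_i}+g_i\Big(\omega(\lambda_i)-\sum_{j<i}\omega(\lambda_i-\lambda_j)-\sum_{j>i+1}\omega(\lambda_j-\lambda_{i+1})\Big).
\end{equation}
Regard the right-hand side as a function of $\lambda_1$ and the gaps. Since $\omega$ is positive, decreasing, and convex, this function has the following properties.
\begin{itemize}
\item It decreases in $\lambda_1$, and it decreases when particles are appended at the end of the list.
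\item It increases in $g_k$ for $k>i$.
\item It increases in $g_k$ for $k<i$, because the derivative of the bracket is at least $\omega'(\lambda_i)-\omega'(\lambda_i-\lambda_1)\ge0$.
\end{itemize}
Let $m$ be the length of $y$. Denote by $\dot g=f(s,g)$ the system \eqref{eq:gap2} for $m$ particles, with $\lambda_1$ replaced by the given function $1/(\Phi_sy)_1$. It is smooth on $(0,\infty)^{m-1}$, and $\partial f_i/\partial g_k\ge0$ for $k\ne i$. The gaps of $\Phi_sy$ solve it. Up to time $\tau$, the first $m-1$ gaps of $\Phi_sx$ satisfy $\dot g\le f(s,g)$. For such systems, a subsolution which starts below a solution stays below it, by the M\"uller--Kamke theorem \cite{Wal}. This proves the claim.

If $t<\tau$, the second alternative in (c) holds. If $\tau\le t$, then $\Phi_\tau x$ is denser than $\Phi_\tau y$ and its first entry is at least as large. Hence all its entries are at least as large, and part (a) gives the first alternative.
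\end{proof}

We shall also need that large masses merge quickly.

\begin{lemma}[Merging of large masses]\label{le:merging}
For $t>0$ and $m\ge1$, one has
\[
(\Phi_tx)_1\ge S_m(x)-\frac{2m}{tS_m(x)} .
\]
\end{lemma}

\begin{proof}
Let $z$ consist of $m$ entries equal to $a:=S_m(x)/m$. Then $z\preceq x$. Consider the arboreal gas on the complete graph with $m$ vertices and edge weight $ta^2$. Comparing coefficients of $h^2$ in \eqref{eq:Q} gives $p_2(\Phi_tz)=a^2\,\E\sum_T|T|^2$. The probability that an edge is present equals its weight times the probability that its endpoints are not connected. Therefore
\[
\frac{ta^2}2\Big(m^2-\E\sum_T|T|^2\Big)=\E|F|\le m .
\]
It follows that $(\Phi_tx)_1\ge(\Phi_tz)_1\ge p_2(\Phi_tz)/(am)\ge am-2/(ta)$.
\end{proof}

\section{Phase transition in the hierarchical model}\label{sec:hier}

\subsection{Reduction to the particle system}

Let $Dx$ be the configuration in which every entry of $x$ is repeated $L$ times. The map $D$ commutes with $\Sigma_h$, and it preserves both $\preceq$ and the relation ``denser''. Define $x^{(n)}=x^{(n)}(\beta)$ by
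\begin{equation}\label{eq:rec}
x^{(0)}:=(1),\qquad x^{(n)}:=\Phi_{\beta J_n}Dx^{(n-1)} .
\end{equation}

\begin{lemma}[Exact recursion]\label{le:rec}
For all $n$, one has $Z_n(\beta,\cdot)=P_{x^{(n)}}$.
\end{lemma}

\begin{proof}
We use induction. Let $t=\beta J_n$ and $a=L^n$. The edges of level less than $n$ form one forest in each of the $L$ blocks of level $n-1$. Given these, the edges of level $n$ form a forest on the set of their trees, and the total weight available between $T$ and $T'$ is $t|T||T'|$.

Let $X$ be the list of tree sizes of $L$ independent samples from $\P_{n-1,\beta}$. Its total mass is always $a$. By the decomposition above and Lemma~\ref{le:ward}, $Z_n$ is proportional to
\[
\E[Q_{X,t}]=e^{t\A_a}\E[P_X]=e^{t\A_a}\big(Z_{n-1}^L\big)=Q_{Dx^{(n-1)},t}.
\]
Since $Z_n(\beta,0)=1$, the claim follows.
\end{proof}

With $x=x^{(n)}$ and $N=L^n$, the lemma gives
\begin{equation}\label{eq:Mx}
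M_n(\beta,h)=1-\frac{p_1(\Sigma_hx)}N=\frac1N\sum_i\frac{hx_i^2}{1+hx_i}.
\end{equation}
Expanding $e^{-Nh}Z_n(\beta,h)$ to fourth order in $h$, we also obtain
\begin{gather}
\E\sum_T|T|^2=p_2(x),\qquad\E\sum_T|T|^3=p_3(x),\label{eq:mom}\\
\E\Big[\Big(\sum_T|T|^2\Big)^2-2\sum_T|T|^4\Big]=p_2(x)^2-2p_4(x).\label{eq:mom4}
\end{gather}
In particular, $\chi_n=p_2(x)/N\le x_1$, $s_n=p_3(x)/p_2(x)$, and $M_n(\beta,h)\le h\chi_n$.

\subsection{Proof of Theorem~\ref{thm:sharp}}

\begin{proof}
By Theorem~\ref{thm:flow}(a), $x^{(n)}(\beta)$ increases with $\beta$ in the order $\preceq$, and $Dx^{(n-1)}\preceq x^{(n)}$. The functions $u^2$ and $hu^2/(1+hu)$ are increasing and convex. This proves the monotonicity statements.

\paragraph{Exchanging the field for a smaller $\beta$.}
Fix $n$ and $h>0$, and put $h_n=h$. For $k=n,\ldots,1$, apply Theorem~\ref{thm:flow}(b) to $Dx^{(k-1)}$, with time $\beta J_k$ and field $h_k$. We obtain $h_{k-1}$ such that
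\begin{gather}
M_{k-1}(\beta,h_{k-1})=M_k(\beta,h_k),\qquad h_k\le h_{k-1}\le h_k+\beta J_kL^k,\label{eq:char}\\
\Phi_{\beta J_k}D\Sigma_{h_{k-1}}x^{(k-1)}\preceq\Sigma_{h_k}x^{(k)}.\label{eq:step}
\end{gather}
By \eqref{eq:char}, the single entry of $\Sigma_{h_0}x^{(0)}$ is $q_n:=1-M_n(\beta,h)$. By \eqref{eq:scale}, the recursion \eqref{eq:rec} started from $(q_n)$ yields $q_nx^{(n)}(q_n^2\beta)$ after $n$ steps. Iterating \eqref{eq:step} therefore gives
\begin{equation}\label{eq:key}
q_n\,x^{(n)}(q_n^2\beta)\preceq\Sigma_hx^{(n)}(\beta).
\end{equation}
All entries on the right are less than $1/h$.

Now let $0<\beta'<(1-\theta(\beta))^2\beta$. Choose $h$ so small that $q:=1-M(\beta,h)$ satisfies $\beta'\le q^2\beta$. Since $q\le q_n$, we get
\[
\chi_n(\beta')\le x_1^{(n)}(\beta')\le\frac1{qh}\qquad\text{for all }n .
\]
In particular, $\theta(\beta')=0$. This shows $(1-\theta(\beta))^2\beta\le\beta_c$, which is part 2. Given $\beta'<\beta_c$, we may take $\beta\in(\beta',\beta_c)$, and so $\sup_n\chi_n(\beta')<\infty$.

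\paragraph{Exponential tails.}
We use \cite[Theorem 1.2]{Pur}: in the arboreal gas on any finite weighted multigraph, distinct edges $e,f$ with a common endpoint satisfy $\P(e,f\in F)\le\P(e\in F)\P(f\in F)$.

Let $S$ and $S'$ be subtrees of the graph with exactly one common vertex. List their edges as $e_1,e_2,\ldots$ and $f_1,f_2,\ldots$, growing outwards from that vertex. Put $\pi(i,j)=\P(e_1,\ldots,e_i,f_1,\ldots,f_j\in F)$. After the earlier edges are contracted, $e_i$ and $f_j$ are adjacent. Hence
\[
\pi(i,j)\,\pi(i-1,j-1)\le\pi(i,j-1)\,\pi(i-1,j).
\]
Multiplying over $i$ and $j$ gives
\begin{equation}\label{eq:subtrees}
\P(S\cup S'\subseteq F)\le\P(S\subseteq F)\,\P(S'\subseteq F).
\end{equation}

This is enough for the tree-graph argument of Aizenman and Newman \cite{AN}. If $k$ given vertices lie in $T_o$, the subtree which they span together with $o$ splits into $2k-1$ edge-disjoint paths, some possibly trivial. These paths are arranged like the edges of one of the $(2k-3)!!$ trivalent trees with $k+1$ labeled leaves. Adding the paths one at a time and using \eqref{eq:subtrees}, we bound the probability that all of them are present by the product of their probabilities. Paths in a forest are unique, so summing over the paths between two vertices gives their connection probability. Summing over all endpoints yields
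\[
\E|T_o|^k\le(2k-3)!!\,\chi^{2k-1}\le k!\,(2\chi^2)^k .
\]
Thus $\E\exp(|T_o|/(4\chi^2))\le2$, and \eqref{eq:tail} follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:giant}}

From now on, we assume \eqref{eq:J}.

\begin{lemma}[Condensation]\label{le:cond}
For every $\beta$, one has $L^{-n}x_1^{(n)}\to\theta(\beta)$ and $L^{-n}x_2^{(n)}\to0$.
\end{lemma}

\begin{proof}
We omit $\beta$ from the notation. By \eqref{eq:Mx}, $S_2(x^{(n)})\le L^nM_n(h)+2/h$ for all $h>0$. Hence $\limsup_nL^{-n}S_2(x^{(n)})\le\theta$. It remains to show $\liminf_nL^{-n}x_1^{(n)}\ge\theta$ when $\theta>0$.

Put $\varepsilon_k:=\beta\sum_{l>k}J_lL^l=C\beta J_{k+1}L^{k+1}$, which tends to zero. By \eqref{eq:char}, $M_n(h)\le M_k(h+\varepsilon_k)$ for $n\ge k$. Therefore
\[
\theta\le M_k(\varepsilon_k)\le M_k(2\varepsilon_k)\le M(2\varepsilon_k)\longrightarrow\theta .
\]
Let $\nu_k$ be the probability measure $L^{-k}\sum_ix_i^{(k)}\delta_{\varepsilon_kx_i^{(k)}}$. By \eqref{eq:Mx}, the last display implies
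\[
\int\frac u{1+u}\,\nu_k(du)\ge\theta,\qquad\int\frac u{(1+u)(1+2u)}\,\nu_k(du)\longrightarrow0 .
\]
Consequently, $\liminf_k\nu_k((R,\infty))\ge\theta$ for every $R>0$. We apply Lemma~\ref{le:merging} to the entries of $Dx^{(k)}$ which exceed $R/\varepsilon_k$. For large $k$, it gives
\[
\frac{x_1^{(k+1)}}{L^{k+1}}\ge\nu_k((R,\infty))-\frac{2\varepsilon_k}{R\beta J_{k+1}L^{k+1}}=\nu_k((R,\infty))-\frac{2C}R .
\]
Let $k\to\infty$ and then $R\to\infty$.
\end{proof}

We pass to the rescaled variables
\[
\xi^{(n)}:=\sqrt{\beta J_{n+1}}\,x^{(n)},\qquad\eta^{(n)}(t):=\Phi_tD\xi^{(n)}\quad(0\le t\le1).
\]
By \eqref{eq:scale}, the recursion becomes autonomous:
\begin{equation}\label{eq:rg}
\xi^{(0)}=(\sqrt\beta/\rho),\qquad\xi^{(n+1)}=\rho^{-1}\Phi_1D\xi^{(n)}.
\end{equation}
We fix the constants $K:=2/\sqrt{L-\rho}$ and $\sigma:=L^{-1}-\rho^{-2}>0$.

\begin{lemma}[A priori bounds at the critical point]\label{le:apriori}
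One has $0<\beta_c<\infty$ and $\theta(\beta_c)=0$. At $\beta=\beta_c$, for all $n$,
\begin{equation}\label{eq:apriori}
\xi_1^{(n)}\le K,\qquad\sigma\le p_2(\xi^{(n)})\le C .
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{le:merging} with $m=L$ gives
\[
\xi_1^{(n+1)}\ge\frac L\rho\,\xi_1^{(n)}\Big(1-\frac2{L(\xi_1^{(n)})^2}\Big).
\]
Once $\xi_1^{(n)}>K$, the sequence grows at least by the factor $(L+\rho)/(2\rho)>1$ in each step. The product of the brackets then has a positive limit, and Lemma~\ref{le:cond} gives $\theta>0$. Conversely, $\theta>0$ implies $\xi_1^{(n)}\to\infty$. So the set
\[
\{\beta:\theta(\beta)>0\}=\bigcup_n\{\beta:\xi_1^{(n)}>K\}
\]
is open and contains all large $\beta$.

Next, $\dot p_2\le p_2^2$ and \eqref{eq:rg} imply
\begin{equation}\label{eq:riccati}
\frac1{p_2(\xi^{(n+1)})}-\frac1\sigma\ge L^{2/d}\Big(\frac1{p_2(\xi^{(n)})}-\frac1\sigma\Big).
\end{equation}
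Since $\chi_n=\beta^{-1}\rho^2L^{2n/d}p_2(\xi^{(n)})$, the set
\[
\{\beta:\sup_n\chi_n(\beta)<\infty\}=\bigcup_n\{\beta:p_2(\xi^{(n)})<\sigma\}
\]
is open and contains all small $\beta$. On this set, $\theta=0$. Hence $\beta_c\in(0,\infty)$, and $\beta_c$ belongs to neither of the two sets.

It remains to bound $p_2$ from above. The first entry is non-decreasing along the flow, so $\eta_1^{(n)}(t)\le\rho K$ at $\beta_c$. Thus
\[
\frac d{dt}\frac1{p_2}=-1+\frac{p_4}{p_2^2}\le-1+\frac{\rho^2K^2}{p_2}
\]
along $\eta^{(n)}$. Also $p_2$ is non-decreasing. If $p_2(\eta^{(n)}(0))\ge2+2\rho^2K^2$, then $1/p_2$ would be negative at time $1$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:giant}]
Only the statement about tree sizes remains. Let $N=L^n$, $t=\beta J_n$, and $a_T=|T|/N$. We first show
\begin{equation}\label{eq:unique}
\E\sum_{T\ne T'}a_T^2a_{T'}^2\le\sqrt{\frac2{tN^2}}\longrightarrow0 .
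\end{equation}
Let $\ell(u,v)$ be the number of edges of level $n$ on the path from $u$ to $v$, or zero if there is no such path. Removing one of these edges gives the identity
\begin{equation}\label{eq:cut}
\E\sum_{u,v}\ell(u,v)=t\,\E\sum_{T\ne T'}|T|^2|T'|^2 ,
\end{equation}
where both sums run over ordered pairs.

Condition on the edges of lower level and on the vertex sets of the trees. Suppose that a tree $T$ consists of $k$ lower-level components, with relative sizes $w_1,\ldots,w_k$ summing to one. They are joined according to a random tree on $\{1,\ldots,k\}$ with law proportional to the product of $w_iw_j$ over its edges. Choose $u,v\in T$ independently and uniformly. By the weighted Cayley formula, the path from $u$ to $v$ visits the components $i_0,\ldots,i_l$, in this order, with probability
\[
w_{i_0}\cdots w_{i_l}(w_{i_0}+\dots+w_{i_l}).
\]
Hence the probability of $\ell(u,v)\ge l$ equals the probability that $l+1$ independent samples from $w$ are distinct, cf.\ \cite{CP}. This is largest for uniform $w$, so it is at most $e^{-l^2/(2k)}$. The mean of $\ell(u,v)$ is therefore at most $2\sqrt{k-1}$.

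Now $k-1$ is at most the number of edges of level $n$ in $F$, which has expectation at most $tN^2/2$. By Jensen's inequality, the left-hand side of \eqref{eq:cut} is at most $N^2\sqrt{2tN^2}$. This proves \eqref{eq:unique}.

By Lemma~\ref{le:cond}, \eqref{eq:mom}, and \eqref{eq:mom4},
\[
\E\sum_Ta_T^2\to\theta^2,\qquad\E\Big[\sum_Ta_T^4-\sum_{T\ne T'}a_T^2a_{T'}^2\Big]\to\theta^4 .
\]
Together with \eqref{eq:unique}, this gives $\E[(\sum_Ta_T^2)^2]\to\theta^4$. So $\sum_Ta_T^2\to\theta^2$ in probability. By \eqref{eq:unique}, the second largest $a_T$ tends to zero in probability. Since $\sum_Ta_T=1$, the largest tends to $\theta$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:crit} and Corollary~\ref{cor:delta}}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Let $\beta=\beta_c$. By \eqref{eq:apriori}, we have $c\le p_2\le C$ along all the paths $\eta^{(n)}$. Moreover, $\xi_1^{(n)}\le\eta_1^{(n)}(t)\le\rho\xi_1^{(n+1)}$.

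\paragraph{Convergence of each entry.}
The configuration $\xi^{(0)}$ has no gaps, so $\xi^{(1)}$ is denser than $\xi^{(0)}$. We apply Theorem~\ref{thm:flow}(c) successively to the pairs $D\xi^{(n+1)}$, $D\xi^{(n)}$. There are two cases.
\begin{itemize}
\item For some $n$, one has $\xi^{(n)}\preceq\xi^{(n+1)}$. By \eqref{eq:rg} and Theorem~\ref{thm:flow}(a), this remains true for all larger $n$. Then $S_k(\xi^{(n)})\le kK$ converges for every $k$.
\item For all $n\ge1$, the configuration $\xi^{(n+1)}$ is denser than $\xi^{(n)}$ and has a smaller first entry. Then $1/\xi_1^{(n)}$ increases, while each gap is non-increasing. So $1/\xi_i^{(n)}$ converges in $(0,\infty]$ for every $i$.
\end{itemize}
In both cases, $\xi_i^*:=\lim_n\xi_i^{(n)}$ exists for all $i$.

\paragraph{The limit is non-zero exactly for $d<6$.}
Put
\[
u:=\frac{p_3}{p_2^3},\qquad\kappa:=\frac{p_5}{p_3}-\frac{p_4}{p_2}.
\]
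Then $0\le\kappa(x)\le x_1^2$, by log-convexity of $k\mapsto p_k$. By \eqref{eq:power}, $\dot u=-3\kappa u$. Hence $u_n:=u(\xi^{(n)})$ satisfies
\begin{equation}\label{eq:u}
u_{n+1}=L^{3/d-1/2}\,u_n\exp\Big(-3\int_0^1\kappa(\eta^{(n)}(t))\,dt\Big).
\end{equation}
By \eqref{eq:apriori}, $c(\xi_1^{(n)})^3\le u_n\le C\xi_1^{(n)}$.

Let $d<6$. If $\xi_1^*=0$, the integrals in \eqref{eq:u} tend to zero, and then $u_n\to\infty$. This is a contradiction, so $\xi_1^*>0$.

Let $d>6$. Then $u_n$, and hence $\xi_1^{(n)}$, decays geometrically. The integrals in \eqref{eq:u} are summable, so
\begin{equation}\label{eq:uhigh}
u_n\sim cL^{(3/d-1/2)n}.
\end{equation}

Let $d=6$ and suppose that $\xi_1^*>0$. Then $\inf_nu_n>0$, so the integrals in \eqref{eq:u} tend to zero. For each $k\ge2$, the functions $p_k(\eta^{(n)}(t))$ and their derivatives are uniformly bounded. Along a subsequence, they all converge uniformly. The limits $\bar p_k(t)$ are positive and solve \eqref{eq:power}. They have the form $\bar p_k(t)=\int a^{k-2}\mu_t(da)$, with finite measures $\mu_t$ on $[0,\rho K]$. Since $\kappa$ vanishes in the limit,
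\[
0=2(\bar p_2\bar p_5-\bar p_3\bar p_4)=\iint(a-b)^2(a+b)\,\mu_t(da)\,\mu_t(db).
\]
Thus each $\mu_t$ is concentrated at a point $a(t)>0$. In other words, $\bar p_k=ma^k$ with $m=\bar p_2^2/\bar p_4$. Equation \eqref{eq:power} becomes $\frac d{dt}\log\bar p_k=\binom k2(m-1)a^2$. Differentiating the identity $\bar p_2\bar p_4=\bar p_3^2$ now gives $m=1$ for all $t$. However, $p_2(Dx)^2\ge Lp_4(Dx)$ for every $x$, so $m(0)\ge L$. This contradiction shows $\xi_1^*=0$.

\paragraph{Completion of the proof for $d<6$.}
We show that $\xi^{(n)}\to\xi^*$ in $\ell^2$. For $m\ge1$, let $q_m(x):=\sum_{j>m}x_j^2$ and $r_m:=q_m/p_2$. By \eqref{eq:ode},
\[
\dot q_m=\sum_{\substack{j,l>m\\j\ne l}}x_j^2x_l^2-2\sum_{i\le m<j}\frac{x_i^2x_j^3}{x_i-x_j}\le q_m^2 .
\]
If $q_m>0$, it follows that
\[
\frac d{dt}\log r_m\le q_m-p_2+\frac{p_4}{p_2}\le-x_1^2+\frac{p_4}{p_2}\le-r_m(x_1^2-x_{m+1}^2).
\]
Along $\eta^{(n)}$, we have $x_1\ge\inf_n\xi_1^{(n)}>0$ and $x_{m+1}^2\le C/m$. So there is $m_0$ such that $\frac d{dt}(1/r_m)\ge c$ for all $m\ge m_0$. The ratio $r_m$ is scale invariant, and $r_{Lm}(Dx)=r_m(x)$. Iterating over $k$ levels gives
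\[
r_{m_0L^k}(\xi^{(n)})\le\frac1{ck}\qquad(n\ge k\ge1).
\]
Together with the convergence of each entry, this proves convergence in $\ell^2$.

Consequently, $\rho^{-n}x^{(n)}\to\zeta:=\rho\beta_c^{-1/2}\xi^*$ in $\ell^2$. Now \eqref{eq:asymp} follows from \eqref{eq:mom}. By Lemma~\ref{le:rec}, the left-hand side of \eqref{eq:limit} equals
\begin{equation}\label{eq:product}
\prod_i\big(1+z\rho^{-n}x_i^{(n)}\big)\exp\big(-z\rho^{-n}x_i^{(n)}\big).
\end{equation}
Such products depend continuously on the sequence in $\ell^2$, locally uniformly in $z$. This proves \eqref{eq:limit}.

\paragraph{Completion of the proof for $d\ge6$.}
Here $\sup_t\eta_1^{(n)}(t)\to0$. Thus $\frac d{dt}(1/p_2)=-1+o(1)$, and \eqref{eq:riccati} is an equality up to an additive error $o(1)$. The sequence $1/p_2(\xi^{(n)})$ is bounded and $L^{2/d}>1$. Therefore
\begin{equation}\label{eq:p2}
p_2(\xi^{(n)})\to\sigma,\qquad p_2(\eta^{(n)}(t))\to\Big(\frac1{L\sigma}-t\Big)^{-1}
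\end{equation}
uniformly in $t\in[0,1]$. This gives $\chi_n\sim AL^{2n/d}$ with $A=\rho^2\sigma/\beta_c$. Since $p_3(\xi^{(n)})\to0$, expanding the logarithm of \eqref{eq:product} gives \eqref{eq:limit}. Moreover, $s_n\sim c\rho^nu_n$. For $d>6$, the formula for $s_n$ follows from \eqref{eq:uhigh}.

To treat $d=6$, consider
\[
R_4:=\frac{p_2p_4}{p_3^2},\qquad R_5:=\frac{p_2^2p_5}{p_3^3}.
\]
They are invariant under $D$ and under scaling. So they are continuous functions of time when the paths $\eta^{(n)}$ are concatenated. For $d\ge6$, equation \eqref{eq:power} and the bound $p_{k+2}\le x_1^2p_k$ give
\[
\dot R_4=p_2\big(2-(1+o(1))R_4\big),\qquad\dot R_5=p_2\big(5R_4-(2+o(1))R_5\big).
\]
Since $p_2\ge c$, we conclude that
\begin{equation}\label{eq:R}
R_4\to2,\qquad R_5\to5 .
\end{equation}
Now $\kappa=(R_5-R_4)u^2p_2^4$, and hence $\frac d{dt}u^{-2}=(18+o(1))p_2^4$. For $d=6$, the prefactor in \eqref{eq:u} is one. By \eqref{eq:p2}, $u_{n+1}^{-2}-u_n^{-2}$ then has a positive limit. So $u_n\sim cn^{-1/2}$, which proves the remaining case of \eqref{eq:asymp}.
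\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:delta}]
Fix a large constant $H\ge1$, and let $k=k(h)$ be the first index with $hs_k\ge H$. By \eqref{eq:asymp}, $hs_k\asymp1$ as $h\downarrow0$, and it suffices to prove $M(\beta_c,h)\asymp h\chi_k$. By \eqref{eq:Mx} and Jensen's inequality,
\[
\frac{h\chi_k}{1+hs_k}\le M_k(\beta_c,h)\le h\chi_k .
\]
It remains to show $M(\beta_c,h)\le CM_k(\beta_c,h)$.

Put $w_n:=\beta_cJ_{n+1}p_2(\Sigma_hx^{(n)})$. Let $X$ be a random variable which takes the value $x_i^{(k)}/s_k$ with probability proportional to $(x_i^{(k)})^2$. Then
\[
w_k\le p_2(\xi^{(k)})\,\E\big[(1+HX)^{-2}\big].
\]
We claim that $w_k\le(1-c)\sigma$ for small $h$. For $d<6$, this follows from the convergence $\xi^{(k)}\to\xi^*\ne0$ in $\ell^2$, provided $H$ is large enough. For $d\ge6$, we have $\E X=1$ and $\E X^2\to2$ by \eqref{eq:R}. The Paley--Zygmund inequality gives $\P(X\ge1/2)\ge1/9$ for large $k$, and the claim follows from \eqref{eq:p2}.

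For a constant field, \eqref{eq:shift} implies
\[
\frac d{dt}p_2(y)\le p_2(y)^2,\qquad\frac d{dt}\log\sum_i(x_i-y_i)\le p_2(y).
\]
By the first inequality, \eqref{eq:riccati} holds with $w_n$ in place of $p_2(\xi^{(n)})$. Thus $w_n\le\min\{\sigma,CL^{-2(n-k)/d}\}$ for $n\ge k$. In the rescaled variables, it also gives $p_2(y)\le Lw_n/(1-Lw_n)\le\rho^2w_n$ during the step from $n$ to $n+1$. By the second inequality and \eqref{eq:Mx},
\[
\log M(\beta_c,h)-\log M_k(\beta_c,h)\le\rho^2\sum_{n\ge k}w_n\le C .
\]
This completes the proof.
\end{proof}

\end{document}
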